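\documentclass[aps,prl,onecolumn,amsmath,amssymb]{revtex4-2}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\id}{{\rm id}}
\newcommand{\AAA}{{\mathfrak A}}
\newcommand{\HH}{{\cal H}}
\newcommand{\LL}{{\cal L}}
\newcommand{\RR}{{\cal R}}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{\|#1\|_{\cal H}}
\newcommand{\bS}{{\bf S}}\newcommand{\bj}{{\bf j}}\newcommand{\bk}{{\bf k}}
\newcommand{\bQ}{{\bf Q}}\newcommand{\bM}{{\bf M}}\newcommand{\bA}{{\bf A}}
\newcommand{\bI}{{\bf I}}\newcommand{\bq}{{\bf q}}\newcommand{\bb}{{\bf b}}

\begin{document}

\title{Superdiffusion in Heisenberg and Hubbard chains from bilocal almost conserved operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bilocal almost conserved operator which overlaps with the current forces the Green-Kubo diffusion constant of a quantum chain to diverge as a power of the time cutoff. The same operator forces the Drude weight to vanish. The theorem holds at finite as well as infinite temperature. It applies to spin transport in the Heisenberg chain and to spin and charge transport in the Hubbard chain. For the Hubbard chain at infinite temperature and any nonzero interaction, we further prove that the dynamical exponents of spin and charge are at most $3/2$, which is their conjectured value.
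\end{abstract}

\maketitle

{\em Introduction.--} Whether a conserved quantity spreads ballistically, diffusively, or at an intermediate rate is decided by the long-time behavior of a current correlation function. In an interacting system this function can rarely be computed, and most rigorous information about it comes from conservation laws.

A linearly extensive charge which overlaps with the current gives a positive Drude weight \cite{mazur}. Prosen \cite{prosen} showed that a quadratically extensive operator $Q$, conserved up to boundary terms, gives the bound $D\ge |Q^j|^2/(8vq)$ on the infinite-temperature Green-Kubo constant. Here $Q^j$ is the overlap with the current, $qn^2$ is the variance of $Q$ on $n$ sites, and $v$ is the Lieb-Robinson velocity. He applied the bound to the Heisenberg and Hubbard chains and left finite temperatures open. Related bounds were developed in Refs.~\cite{mkp,doyon,ad}. Reference~\cite{doyon} also obtains superdiffusive exponents from assumptions on dynamical three-point functions.

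Simulations and generalized hydrodynamics indicate that in fact $D=\infty$, with dynamical exponent $z=3/2$, in integrable chains with nonabelian symmetry \cite{num,idmp,ghd}. This includes the Hubbard chain \cite{idmp,hubkpz}, although a finite low-temperature charge diffusion constant has also been advocated \cite{cs}. The vanishing of the Drude weights has been argued from the Bethe ansatz \cite{carmelo}.

For the Heisenberg chain at infinite temperature, $z=3/2$ is now a theorem. Takasan \cite{takasan} gives a proof and reports other recent derivations \cite{others}, one of which addresses rational spin chains more generally. His proof uses explicit unitary Lax operators coupling one site to an auxiliary spin of arbitrary size. The Hubbard chain is outside this family, and we know of no proof that either of its diffusion constants is infinite.

In this Letter we prove two results. Theorem 1 assumes only a bilocal almost conserved operator, the structure behind both examples of Ref.~\cite{prosen}. It replaces the finite bound by a power-law divergence, excludes ballistic transport, and covers finite temperatures. Theorem 2 reaches the conjectured exponent in the lower bound for the Hubbard chain at infinite temperature. Neither result assumes any decay of correlations in time.

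{\em Inequalities for the Green-Kubo integral.--} Let $\AAA_\Lambda$ be the matrix algebra of the sites $\Lambda\subset\mathbb Z$, and let $a_x$ be the translate of $a$ by $x$. A self-adjoint $h\in\AAA_{[0,1]}$ defines the open-chain Hamiltonians $H_\Lambda$, the derivation $\delta a=\ii\sum_x[h_x,a]$, and the infinite-chain dynamics $\tau_t$. The letters $C,c$ denote positive constants which may change from line to line. The Lieb-Robinson bound (LRB) \cite{lr} says that, for $a\in\AAA_{[-d,d]}$, the operator $\tau_t(a)$ lies within $C(d+1)\|a\|e^{v|t|-r}$ of $\AAA_{[-d-r,d+r]}$.

Let a compact simple Lie group act on each site, with generators obeying $[S^a,S^b]=\ii f^{abc}S^c$. We take $f$ totally antisymmetric with $f^{abc}f^{dbc}=2\delta^{ad}$. Bold letters denote vectors, that is, multiplets in the adjoint representation. The corresponding plain letter denotes one fixed component, and $({\bf X}\times{\bf Y})^a=f^{abc}X^bY^c$. We assume $[h,\bS_0+\bS_1]=0$, so the current $\bj=\ii[h,\bS_1]$ satisfies $\delta\bS_x=\bj_{x-1}-\bj_x$.

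Our hypothesis is that, for some self-adjoint vector $\bk\in\AAA_{[0,1]}$, the {\em bilocal} operator
\begin{equation}
\bQ_\Lambda=\sum_{x,y\in\Lambda}^{x<y}\bS_x\times\bS_y+\sum_{x,x+1\in\Lambda}\bk_x
\label{Q}
\end{equation}
is {\em almost conserved}, in the sense that for some local $\bb$
\begin{equation}
\bS_0\times\bj_0-\bj_0\times\bS_1+\delta\bk=\bb_0-\bb_1 .
\label{almost}
\end{equation}
The left side is the density of $\ii[H_\Lambda,\bQ_\Lambda]$, so (\ref{almost}) says that this commutator telescopes to the ends of $\Lambda$.

Let $\omega$ be a state invariant under translations, the dynamics and the group, such that
\begin{equation}
|\omega(ab)-\omega(a)\omega(b)|\le C\|a\|\|b\|e^{-cr},\qquad a\in\AAA_{(-\infty,0]},\ b\in\AAA_{[r,\infty)} .
\label{cluster}
\end{equation}
The Gibbs state has these properties at every inverse temperature $0\le\beta<\infty$ \cite{araki}. All vectors have zero mean in $\omega$. On exponentially localized operators define
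$$(a,b)=\sum_x\left[\omega(a^\dagger b_x)-\omega(a^\dagger)\omega(b)\right].$$
This form is nonnegative and defines the Hilbert space $\HH$ of extensive observables \cite{doyon}. In $\HH$ constants vanish and $a_x$ equals $a$; we write $\equiv$ for equality in $\HH$. The dynamics acts as a strongly continuous unitary group $e^{\ii t\LL}$, with $\ii\LL a\equiv\delta a$ for local $a$.

With $C(t)=(j,\tau_tj)$, the Green-Kubo integral with time cutoff $1/\lambda$ is
\begin{equation}
D(\lambda)=\int_{-\infty}^\infty\dd t\,e^{-\lambda|t|}C(t)=2\lambda\left(j,(\lambda^2+\LL^2)^{-1}j\right).
\end{equation}
As $\lambda\to0$, $D(\lambda)$ tends to the constant $D$ of Ref.~\cite{prosen} whenever that exists, and $\lambda D(\lambda)/2$ tends to the Drude weight. A dynamical exponent $z$ means $D(\lambda)=\lambda^{1-2/z+o(1)}$. We set $\chi=(S,S)$ and $Q^j=\lim_{\Lambda\to\mathbb Z}\omega(jQ_\Lambda)$. This limit exists by (\ref{cluster}).

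\medskip\noindent
{\bf Theorem 1:} {\em Assume (\ref{almost}) and (\ref{cluster}). If $Q^j\ne0$, then
\begin{equation}
D(\lambda)\ge c\,\lambda^{-1/7}\ \text{ for all small }\lambda,\qquad\text{and}\qquad\limsup_{\lambda\to0}\lambda^{1/4}D(\lambda)>0 .
\label{lower}
\end{equation}
If $\chi>0$ and $(S,j)=0$, then, whatever the value of $Q^j$, for all small $\lambda$}
\begin{equation}
D(\lambda)\le\frac{C}{\lambda\log(1/\lambda)} .
\label{upper}
\end{equation}

Thus the diffusion constant is infinite, $z\le8/5$ if $z$ exists, and the Drude weight is zero.

\medskip\noindent
{\bf Proof:} We truncate $Q$ at a distance $\ell$. The truncated operator can change only through transport of the charge $S$ itself. Slow transport would therefore make it long lived, and its overlap with $j$ would then force fast transport.

{\em (i) Clustering.} Joint cumulants of at most six fixed local operators, with the order of the factors kept, satisfy
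\begin{equation}
\left|\omega^{\rm c}(\tau_{t_1}a^1_{x_1},\ldots,\tau_{t_n}a^n_{x_n})\right|\le Ce^{v\max|t_i|-cd},\qquad d=\max|x_i-x_l| .
\label{cum}
\end{equation}
Indeed, the points $x_i$ leave a gap of length at least $d/5$. Use the LRB to truncate each operator at a third of this gap. The state then factorizes across the gap up to the error (\ref{cluster}), and mixed cumulants of a product state vanish.

For local operators of zero mean, define the Wick products ${:}ab{:}=ab-\omega(ab)$ and
$${:}abc{:}=abc-\omega(ab)c-\omega(ac)b-\omega(bc)a-\omega(abc).$$
A {\em Wick sum} $P$ is such a product with one factor at the origin and the positions of the others summed against a kernel $K$. In the cumulant expansion of $(P,P')$, only those partitions survive in which every block meets both $P$ and $P'$. Summing first over the positions of the factors of $P'$ gives
\begin{equation}
|(P,P')|\le C\|K\|_1\|K'\|_\infty .
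\label{wick}
\end{equation}

{\em (ii) Transferred charge.} Let $\bI_x=\int_0^t\dd t'\,\tau_{t'}\bj_x$, so that $\tau_t\bS_x-\bS_x=\bI_{x-1}-\bI_x$. For $|p|\le\pi$ put
$$V(p,t)=\sum_x\cos(px)\,\omega(I_0I_x),\qquad \Gamma(t)=V(0,t),\qquad W(t)=1+\sup_pV(p,t).$$
The function $V^{1/2}$ is a $\tau$-invariant seminorm of $I_0$. The triangle inequality and the continuity equation therefore give, for positive integers $n$,
\begin{equation}
V(p,nt)\le n^2V(p,t),\qquad V(p,t)\le C\min(t^2,p^{-2}).
\label{V1}
\end{equation}
For $t\ge1$, (\ref{cum}) shows that $V$ is an even trigonometric polynomial of degree $Ct$, plus a remainder that is uniformly bounded together with its second derivative. Bernstein's inequality gives $|\partial_p^2V|\le Ct^2W(t)$, hence
\begin{equation}
V(p,t)\le\Gamma(t)+Cp^2t^2W(t).
\label{V2}
\end{equation}
Finally, $\min(t^2,4/y^2)\le5/(\lambda^2+y^2)$ when $t\le1/\lambda$. By the spectral theorem,
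\begin{equation}
\Gamma(t)\le3D(\lambda)/\lambda\qquad(t\le1/\lambda).
\label{GD}
\end{equation}

{\em (iii) Truncation.} Tapered bilinear trial operators also appear in Ref.~\cite{takasan}. We take $\psi(r)=\ell^{-2}\max(0,\ell-|r-2\ell|)$, which has unit sum, and define
$$\bq=\bk+\sum_{r\ge1}\varphi(r)\,\bS_0\times\bS_r,\qquad\varphi(r)=\sum_{r'\ge r}\psi(r').$$
By (\ref{wick}), $\nn{q}^2\le C\ell$. Summation by parts and (\ref{almost}) give
\begin{equation}
\delta\bq\equiv\sum_r\psi(r)\left(\bj_0\times\bS_{r+1}-\bS_0\times\bj_r\right).
\label{dq}
\end{equation}
This equation can be integrated exactly:
\begin{equation}
\tau_t\bq-\bq\equiv\sum_r\psi(r)\left(\bI_0\times\tau_t\bS_{r+1}-\bS_0\times\bI_r\right).
\label{intq}
\end{equation}
To check it, differentiate the bracket in $t$. The result is $\tau_t$ of the bracket in (\ref{dq}), plus $\bI_{-1}\times\tau_t\bj_r-\bI_0\times\tau_t\bj_{r+1}\equiv0$.

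Let $1\le t\le c_0\ell$, with $c_0$ small and $\ell$ large. The two factors in (\ref{dq}) and (\ref{intq}) are at least $\ell$ sites apart. By (\ref{cum}), cumulants containing both of them contribute only $O(e^{-c\ell})$. From (\ref{dq}) we get $(j,\tau_{t'}q)=Q^j+O(e^{-c\ell})$ for $0\le t'\le t$.

The right side of (\ref{intq}) consists of finitely many sums $\sum_r\psi(r)a_0b_r$. In each, one factor is a component of $\bI$, and the other has a uniformly bounded structure factor. Write $F_{ab}(p)=\sum_xe^{\ii px}\omega(a_0b_x)$. Up to $O(e^{-c\ell})$, the squared norm of such a sum is given by two pairings, which are bounded by
$$\int\frac{\dd p}{2\pi}\,|\hat\psi(p)|^2\left[F_{aa}(p)F_{bb}(-p)+|F_{ab}(p)F_{ba}(-p)|\right]\le C\int\dd p\,|\hat\psi(p)|^2V(p,t).$$
Here we used $|F_{ab}|^2\le F_{aa}F_{bb}$. Since $\int|\hat\psi|^2\le C/\ell$ and $\int p^2|\hat\psi|^2\le C/\ell^3$, (\ref{V2}) yields
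$$\nn{\tau_tq-q}^2\le C\left[\Gamma(t)/\ell+t^2W(t)/\ell^3\right].$$
Now let $\bar q=t^{-1}\int_0^t\dd t'\,\tau_{t'}q$, so that $\ii\LL\bar q\equiv(\tau_tq-q)/t$. As in the resolvent method for stochastic lattice gases \cite{lqsy}, we use the Cauchy-Schwarz inequality in the form
$$|(j,\bar q)|^2\le\frac{D(\lambda)}{2\lambda}\left(\lambda^2\nn{\bar q}^2+\nn{\LL\bar q}^2\right).$$
It gives
\begin{equation}
|Q^j|^2\le C\,\frac{D(\lambda)}{\lambda}\left[\lambda^2\ell+\frac{\Gamma(t)}{t^2\ell}+\frac{W(t)}{\ell^3}\right],\qquad1\le t\le c_0\ell .
\label{key}
\end{equation}

{\em (iv) Lower bounds.} For the first claim we may suppose $D(\lambda)\le\lambda^{-1/7}$. Take $\ell=\lceil\lambda^{-6/7}\rceil$ and $t=\lambda^{-5/7}$. By (\ref{GD}) and $W(t)\le Ct^2$, each term in the bracket of (\ref{key}) is $O(\lambda^{8/7})$. Hence $D(\lambda)\ge c\lambda^{-1/7}$.

For the second claim we may suppose $D(\lambda)\le C\lambda^{-1/4}$ for all $\lambda\le1$. Then $\Gamma(t)\le Ct^{5/4}$ for $t\ge1$. Equations (\ref{V1}) and (\ref{V2}) give
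$$V(p,nt)\le\min\left\{n^2\Gamma(t)+Cp^2n^2t^2W(t),\ Cp^{-2}\right\}\le n^2\Gamma(t)+Cnt\,W(t)^{1/2}.$$
Given $t'\ge1$, choose $n=\lfloor t'^{1/3}\rfloor$ and $t=t'/n$. The ratio $\rho(t)=W(t)/t^{3/2}$ then obeys $\rho(t')\le C+C\rho(t)^{1/2}$, with $1\le t\le t'$. Taking suprema over bounded intervals shows that $\rho$ is bounded. Now take $\ell=\lceil\lambda^{-3/4}\rceil$ and $t=\lambda^{-2/3}$ in (\ref{key}). Each term in the bracket is $O(\lambda^{5/4})$, so $D(\lambda)\ge c\lambda^{-1/4}$. This proves (\ref{lower}).

{\em (v) Upper bound.} Let $\Lambda=[1,\ell]$, $\bM=\sum_{x\in\Lambda}\bS_x$ and ${\bf F}_\ell=\ell^{-1}\bQ_\Lambda\times\bM$. Expansion in Wick sums and (\ref{wick}) give $\nn{F_\ell}\le C\ell$. By (\ref{almost}),
$$\ell\,\delta{\bf F}_\ell=\left(\bj_0\times\bM-\bM\times\bj_\ell+\bb'_0+\bb''_\ell\right)\times\bM+\bQ_\Lambda\times(\bj_0-\bj_\ell),$$
with fixed local $\bb',\bb''$ of zero mean. Expand this in Wick products. In each of the first two terms, contracting the two factors $\bM$ gives $-2\omega(M^2)$ times the current. The contraction inside $\bQ_\Lambda$ vanishes by symmetry. Every other contraction leaves a constant or a component of $\bS$. Hence
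\begin{equation}
\delta F_\ell\equiv-4\chi_\ell\,j+P_\ell+(\text{components of }\bS),\qquad\chi_\ell=\omega(M^2)/\ell\to\chi .
\label{decomp}
\end{equation}
Here $P_\ell$ consists of a fixed number of Wick sums with $\|K\|_\infty\le C/\ell$ and $\|K\|_1\le C\ell$. Different scales are therefore almost orthogonal: $|(P_\ell,P_{\ell'})|\le C\ell/\ell'$ for $\ell\le\ell'$.

Average (\ref{decomp}) over $\ell=2^{n+1},2^{n+2},\ldots,2^{2n}$. The averages satisfy $\nn{\bar P}^2\le C/n$ and $\nn{\bar F}\le C4^n$. Take the inner product with $y=\lambda^2(\lambda^2+\LL^2)^{-1}j$, and put $\kappa=(y,j)=\lambda D(\lambda)/2$. We have $\nn{y}^2\le\kappa$ and $\nn{\LL y}^2\le\lambda^2\kappa$. Also $(y,\bS)=(j,\bS)=0$, because $\LL\bS\equiv0$. Thus $\chi\kappa^{1/2}\le C(\lambda4^n+n^{-1/2})$. Choosing $4^n$ of order $\lambda^{-1/2}$ proves (\ref{upper}). \hfill$\square$

\medskip
Two facts about Gibbs states help in applying the theorem. They rest on Araki's results for one-dimensional chains \cite{araki}. Local operators are entire analytic for $\tau$, and the constants in (\ref{cluster}) are locally uniform in $\beta$. Moreover, each real $\beta$ has a complex neighborhood in which $\omega(a)$ is holomorphic and bounded by $C^{|\Lambda|}\|a\|$, for all intervals $\Lambda$ and $a\in\AAA_\Lambda$.

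First, $\chi>0$ at every $\beta$. Otherwise $M'=\sum_x\max(0,1-|x|/L)S_x$ would satisfy $\omega(M'^2)=O(1/L)$. For a raising operator $a$ at the origin, $\omega(a^\dagger[M',a])$ is nonzero and independent of $L$. By the KMS condition it equals $\omega(\tau_{-\ii\beta}(a)a^\dagger M')-\omega(a^\dagger aM')$, which would tend to zero.

Second, $Q^j$ is real analytic in $\beta$. A term of diameter $d$ in its series is bounded by $C^d$ in a complex disc and by $Ce^{-cd}$ on the real diameter of that disc. By the two-constants theorem, the series converges uniformly in a smaller disc. So if $Q^j\ne0$ at $\beta=0$, its zeros in $\beta$ are isolated.

{\em Superdiffusion in the Heisenberg chain.--} For spins $1/2$ with $h=J\,\bS_0\cdot\bS_1$, the current is $\bj=J\,\bS_0\times\bS_1$. Up to a constant, $h$ is $J/2$ times the permutation of the two sites. Therefore
$$\bS_0\times\bj_0-\bj_0\times\bS_1=\ii[h,\bS_0\times\bS_1]=-J^{-1}[h,[h,\bS_1]]=\tfrac12J(\bS_0-\bS_1).$$
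This is (\ref{almost}) with $\bk=0$, and (\ref{Q}) is the Yangian generator used in Ref.~\cite{prosen}. Reflection symmetry gives $(S,j)=0$, and $Q^j=J/8$ at $\beta=0$.

Hence the spin Drude weight vanishes at every nonzero temperature. The bounds (\ref{lower}) hold at all high temperatures, and at all other nonzero temperatures except possibly isolated ones. The same calculation applies to the $SU(N)$ permutation chains. For spin $1/2$ at $\beta=0$, the result of Ref.~\cite{takasan} is stronger.

{\em Superdiffusion in the Hubbard chain.--} Write $c_x=(c_{x\uparrow},c_{x\downarrow})^T$ and $\nu_x=(n_{x\uparrow}-\frac12)(n_{x\downarrow}-\frac12)$, and take
$$H=\sum_x\left(-c_x^\dagger c_{x+1}-c_{x+1}^\dagger c_x+U\nu_x-\mu\,c_x^\dagger c_x\right),\qquad U\ne0 .$$
A Jordan-Wigner transformation ordered by sites maps even local operators to local operators of a chain with four states per site. We have $S^a_x=\frac12c_x^\dagger\sigma^ac_x$ and $j^a=-\frac\ii2(c_0^\dagger\sigma^ac_1-c_1^\dagger\sigma^ac_0)$. The one-site identity $\{S^a,c^\dagger\}=-[\nu,c^\dagger]\sigma^a$ and its adjoint give
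$$(\bS_0\times\bj_0-\bj_0\times\bS_1)^a=\tfrac12\epsilon^{abc}\{S_0^b+S_1^b,j^c\}=-\ii[\nu_0+\nu_1,j^a].$$
The total current commutes with the hopping term, so (\ref{almost}) holds with $\bk=\bj/U$. The operator (\ref{Q}) is then the Yangian generator of Uglov and Korepin \cite{uk}. Again $(S,j)=0$ by reflection. At $\beta=0$ one finds $Q^j=1/(4U)$ and $\chi=1/8$.

The conclusions reached for the Heisenberg chain thus hold for spin transport in zero field, at every $\mu$. The transformation $c_{x\downarrow}\to(-1)^xc^\dagger_{x\downarrow}$ exchanges spin and charge and reverses $U$. So they also hold for charge transport at half filling, in any magnetic field.

At infinite temperature the full Yangian gives a better exponent.

\medskip\noindent
{\bf Theorem 2:} {\em Let $U\ne0$, and let $D(\lambda)$ be the spin or the charge Green-Kubo integral of the Hubbard chain in the tracial state $\ave{\cdot}$. For every $\alpha>0$ there is $c>0$ such that, for all small $\lambda$,}
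\begin{equation}
\max_{\lambda\le\lambda'\le1}D(\lambda')\ge c\,\lambda^{-1/3+\alpha}.
\label{sharp}
\end{equation}

In particular, $z\le3/2$ if $z$ exists. Since $D(\lambda)=\lambda^2\int_0^\infty\dd t\,e^{-\lambda t}\Gamma(t)$, the mean-square spread $\Gamma(t)$ is not $O(t^{4/3-\alpha})$ for any $\alpha>0$.

\medskip\noindent
{\bf Proof:} It suffices to treat spin. We send a large auxiliary spin $\bA$, of size $s$, through the chain. This changes the current by the time derivative of the magnetization stored in $\bA$. That identity was used for the Heisenberg chain in Ref.~\cite{takasan}, to prove an upper bound; see also \cite{others}. Here we construct the passage for the Hubbard chain, and use the stored magnetization as the trial operator of a lower bound.

{\em (i) Local gates.} Let $\varepsilon$ be a coupling such that $\theta=s\varepsilon$ is small. Let $\Theta$ be time reversal, the antilinear automorphism which reverses $\bS_x$ and $\bA$ and fixes $h$ and $\bj$.

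We claim that for every $N\ge2$ there are local self-adjoint operators $w^{(n)},B^{(n)}$, $1\le n\le N$, with the following properties. They commute with the total spin, including $\bA$. They are $s$-independent polynomials in $\bA$ of degree at most $n$, and
\begin{equation}
w^{(1)}=\bA\cdot\bS_0,\qquad w^{(2)}=\tfrac12\bA\cdot\bk,\qquad\Theta w^{(n)}=(-1)^{n+1}w^{(n)} .
\label{w}
\end{equation}
Furthermore, $g=\exp(\ii\sum_n\varepsilon^nw^{(n)})$ and $B=\sum_n\varepsilon^nB^{(n)}$ satisfy
\begin{equation}
g_x^\dagger(H_\Lambda+B_{x+1})g_x=H_\Lambda+B_x+O(\theta^{N+1})
\label{flat}
\end{equation}
in operator norm, uniformly in $s$, whenever $\Lambda$ extends beyond their supports.

We use three published facts.

(F1) On the span of configurations with finitely many electrons on $\mathbb Z$, the operators $\bM=\sum_x\bS_x$ and $\bQ=\bQ_{\mathbb Z}$ commute with $H$ and represent the Yangian $Y(sl_2)$ \cite{uk}. In our normalization its coproduct is $\Delta M^a=M^a\otimes1+1\otimes M^a$ and $\Delta Q^a=Q^a\otimes1+1\otimes Q^a+\epsilon^{abc}M^b\otimes M^c$.

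(F2) Let $\sigma_u$ be the automorphism $\bQ\to\bQ+u\bM$. There is a unique formal series $\RR(u)=1+\sum_{n\ge1}\RR_nu^{-n}$, with $\RR_n\in Y\otimes Y$, such that
$$(\id\otimes\Delta)\RR=\RR_{13}\RR_{12},\qquad\RR\,(\sigma_u\otimes\id)\Delta(y)=(\sigma_u\otimes\id)\Delta^{\rm op}(y)\,\RR\quad(y\in Y).$$
It equals $1$ if either factor is in the trivial representation. It also obeys $(\Delta\otimes\id)\RR=\RR_{13}\RR_{23}$, $(\sigma_a\otimes\id)\RR(u)=\RR(u+a)$, and \cite{drinfeld}
$$\log\RR=2\ii u^{-1}M^a\otimes M^a+2\ii u^{-2}(M^a\otimes Q^a-Q^a\otimes M^a)+O(u^{-3}).$$

(F3) The assignment $\bM\to\bA$, $\bQ\to a\bA$ is a representation of $Y$. For $a=0$ it is a subrepresentation of a tensor product of $2s$ such representations of spin $1/2$, with complex shifts $|a_i|\le Cs$ \cite{cp}.

Put $u=2/\varepsilon$. Evaluate the first factor of $\RR$ in (F3) with $a=0$, and the second in (F1). This gives a formal series $T=1+\sum_n\varepsilon^nT_n$ which commutes with $H$ and with $\bA+\bM$. Uniqueness in (F2) implies $T^\dagger=T^{-1}$ and $\Theta T(\varepsilon)=T(-\varepsilon)$.

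By (F3), $T$ is a restriction of a product of $2s$ series, each of the form $1+\sum_l\varepsilon^lO(s^{l-1})$ at fixed electron number. So the matrix elements of $T_n$ between configurations are polynomials in $\bA$ of norm $O(s^n)$. Their degree is therefore at most $n$.

Each $T_n$ is a polynomial in $\bM$ and $\bQ$ which annihilates the vacuum. It is thus a translation-invariant sum of normal-ordered monomials $c^\dagger_{x_1}\cdots c^\dagger_{x_p}c_{y_p}\cdots c_{y_1}$, with $p\ge1$ and with $p$ and $|x_i-y_i|$ bounded. Suppose a configuration splits into two groups separated by a sufficiently long empty interval. On it, $\bM$ and $\bQ$ act through the coproduct. Hence $T=T^{\rm right}T^{\rm left}$ there, to any prescribed order.

We construct $w^{(n)}$ by induction, so that the ordered product $\cdots g_1g_0g_{-1}\cdots$ agrees with $T$ through order $n$. The product built from $w^{(1)},\ldots,w^{(n-1)}$ has the same normal-ordered form and the same factorization as $T$. Its difference $Z$ from $T$ at order $n$ is therefore additive on separated groups, $Z=Z^{\rm left}+Z^{\rm right}$.

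This forces the monomials of $Z$ to have bounded diameter. To see it, suppose that the terms with fewer than $p$ annihilators have bounded diameter, and apply $Z$ to $p$ electrons split by a long gap. Those terms act additively. The $p$-body terms annihilate each group separately, so by additivity they also annihilate the whole configuration.

Thus $Z=\ii\sum_xw^{(n)}_x$, where we assign each monomial to its leftmost site. The degree bound and the symmetries pass to $w^{(n)}$, and unitarity of both series makes it self-adjoint. The expansion of $\log\RR$ and the Baker-Campbell-Hausdorff formula give $w^{(1)}$ and $w^{(2)}$ as in (\ref{w}).

Next, suppose that (\ref{flat}) holds below order $\varepsilon^n$, where $n\le N$, with a local defect $d_x$ at that order. Apply it successively for all $x$, on finite configurations. Since $T$ commutes with $H$, we obtain $\sum_xd_x=0$. Normal-ordered monomials are linearly independent, so $d_0=B^{(n)}_0-B^{(n)}_1$ for a unique local $B^{(n)}$ without constant term. This operator inherits the required properties and removes the defect. Finally, the coefficient of $\varepsilon^n$ in the remainder of (\ref{flat}) has norm at most $(Cs)^n$. This proves the claim. Choose $R\ge2$ so that $g$ acts on the sites $[0,R]$ and $B$ on $[-R,R]$.

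{\em (ii) The stored magnetization.} We may assume $\alpha<1/3$. Set
$$\varepsilon=\lambda^{1/3},\qquad s=\lfloor\lambda^{-(1-\alpha)/3}\rfloor,\qquad L=\lceil\lambda^{-4}\rceil .$$
Then $\theta\simeq\lambda^{\alpha/3}$. Fix $N$, depending only on $\alpha$, so that $\theta^{N+1}\le L^{-4}$ for small $\lambda$. Work on $\Lambda=[-L,2L]$, with $a=-L+R+1$ and $b=2L-R-2$. Put
$$G=g_b\cdots g_a,\qquad H^-=H_\Lambda+B_a,\qquad H^+=H_\Lambda+B_{b+1}.$$
By (\ref{flat}), $\|GH^-G^\dagger-H^+\|=O(L^{-3})$. From now on $\ave{\cdot}$ includes the normalized trace over $\bA$. With $M_{>x}=\sum_{y>x}S_y$, define
$$m_x=G^\dagger(M_{>x}+A)G-M_{>x},\qquad m=\sum_{x=1}^Lm_x,\qquad J=\sum_{x=1}^Lj_x .$$
For $1\le x\le L$ we have $\ii[H^-,M_{>x}]=\ii[H^+,M_{>x}+A]=j_x$. Therefore
\begin{equation}
\ii[H^-,m]=G^\dagger JG-J+O(L^{-1}).
\label{dm}
\end{equation}

Under $H^-$, the operators $J$ and $G^\dagger JG$ both have autocorrelation $L\,C(t)+O(1+t^2)$. For the second operator, conjugate by $G$ and replace $GH^-G^\dagger$ by $H^+$. For $|t|\le L^{1/2}$ the statement then follows from the LRB, which also gives $\sum_x|x||\ave{j\,\tau_tj_x}|\le C(1+t^2)$. For larger $|t|$ it follows from $\ave{J^2}=O(L)$.

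Let $\LL_-=[H^-,\,\cdot\,]$ and $f=(\lambda^2+\LL_-^2)^{-1/2}$. The function $(\lambda^2+y^2)^{-1/2}$ is the Fourier transform of a positive kernel with mass $\lambda^{-1}$ and second moment $\lambda^{-3}$. So the quadratic form of $f$ equals $L(E+o(1))$ on both $J$ and $G^\dagger JG$, where
\begin{equation}
E=\left(j,(\lambda^2+\LL^2)^{-1/2}j\right)=\frac1\pi\int_0^\infty\dd y\,\frac{D(\sqrt{\lambda^2+y^2})}{\sqrt{\lambda^2+y^2}}\le C+C\log\frac1\lambda\max_{\lambda\le\lambda'\le1}D(\lambda').
\label{E}
\end{equation}
Now use $\ave{Jm}^2\le\ave{J\,fJ}\ave{m\,f^{-1}m}$, the inequality $f^{-1}\le\lambda+\LL_-^2f$, and (\ref{dm}). This gives
\begin{equation}
\left(\frac{\ave{Jm}}{L}\right)^2\le(E+1)\left[\lambda\frac{\ave{m^2}}{L}+5(E+1)\right].
\label{key2}
\end{equation}
We prove below the two static estimates
\begin{equation}
\frac{\ave{m^2}}{L}\le\frac{Cs^2}{\varepsilon^2},\qquad\frac{\ave{Jm}}{L}=(1+o(1))\,\frac{Q^j}{3\chi}\,s^2\varepsilon .
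\label{static}
\end{equation}
Since $\lambda=\varepsilon^3$, they turn (\ref{key2}) into $E+1\ge cs^2\varepsilon\ge c\lambda^{-1/3+2\alpha/3}$. With (\ref{E}), this proves (\ref{sharp}).

{\em (iii) The norm of $m$.} Gates $g_y$ with $y>x$ commute with $M_{>x}+A$, and those with $y\le x-R$ commute with $M_{>x}$. Hence
$$m_x=G_x^\dagger\tilde m_xG_x,\qquad G_x=g_{x-R}\cdots g_a,$$
where $\tilde m_x$ acts on $\bA$ and on the sites $[x-R+1,x+R]$. Each gate conserves total spin, so it changes $A$ only by $O(\theta)$. Thus $\tilde m_x=A+O(\theta)$.

Consider the operators on $\bA$ and the sites $[0,R-1]$ which transform as the chosen component of a vector, with the normalized Hilbert-Schmidt norm. On this space define
$$\Phi(X)=\tr_R\,(g^\dagger X_1g),$$
where $X_1$ is $X$ shifted by one site and $\tr_R$ is the normalized trace over site $R$. Let $\bar m=A+O(\theta)$ be the partial trace of $\tilde m_{R-1}$ over the sites $\ge R$. If $X$ acts only on $\bA$ and on sites $\le y$, tracing out the sites to the right of $y$ one at a time gives
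\begin{equation}
\ave{X\,m_{y+r}}=\ave{G_yXG_y^\dagger\,(\Phi^r\bar m)_{y-R+1}},\qquad r\ge0 .
\label{transfer}
\end{equation}

Let $e$ be $A$ normalized to unit length. By the Wigner-Eckart theorem, the only vectors acting on the auxiliary spin alone are multiples of $\bA$. So at $\varepsilon=0$ the map $\Phi$ fixes $e$, and $\Phi^R$ vanishes on the orthogonal complement of $e$. The gate perturbs $\Phi$ by $O(\theta)$. There is thus a single eigenvalue $\gamma$ near $1$, with a rank-one spectral projection $\Pi=|e\rangle\langle e|+O(\theta)$, and
\begin{equation}
\Phi^r=\gamma^r\Pi+O\big((C\theta)^{\lfloor r/R\rfloor}\big).
\label{spec}
\end{equation}

To find $\gamma$, use spin conservation to write $g^\dagger\bA g-\bA=\varepsilon\,\bA\times\bS_0+O(\theta^2)$. It follows that
$$\ave{e\,\Phi e}=1-\frac{\ave{(g^\dagger Ag-A)^2}}{2\ave{A^2}}=1-\chi\varepsilon^2+O(\theta\varepsilon^2),\qquad\Phi e-e=O(\varepsilon).$$
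The adjoint map traces over site $0$, which removes the first-order term. So $\Phi^\dagger e-e=O(\theta\varepsilon)$. The eigenvector has the form $e+e'$ with $e'\perp e$ and $e'=O(\varepsilon)$. Consequently
\begin{equation}
\gamma=\ave{e\,\Phi(e+e')}=1-\chi\varepsilon^2\left(1+O(\theta)\right).
\label{gamma}
\end{equation}
Taking $X=m_{y-R}$ in (\ref{transfer}) gives $|\ave{m_xm_{x'}}|\le Cs^2|\gamma|^{|x-x'|}$. This proves the first estimate in (\ref{static}).

{\em (iv) The overlap with the current.} Taking $X=j_{y-1}$ in (\ref{transfer}) gives $\ave{j_{y-1}m_{y+r}}=\phi(\Phi^r\bar m)$, with a linear functional $\phi$ of norm $O(1)$. We determine its value on the slow mode from
\begin{equation}
\phi(\Phi^{r_0}A)=\ave{j_{y-1}\,G_{y+r_0}^\dagger AG_{y+r_0}},\qquad r_0=(N+2)R .
\label{amp}
\end{equation}
Gates supported to the left of $j_{y-1}$ cancel in the trace. What remains is a product $\hat G$ of a fixed number of gates $g_x$, with $x$ in an interval $\Lambda'$ that contains $y-1$ and $y$ in its interior.

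By spin conservation, the coefficient of $\varepsilon^n$ in $\hat G^\dagger A\hat G-A$ has degree at most $n$ in $\bA$ and norm at most $(Cs)^n$. Its trace over $\bA$ is a polynomial in $s(s+1)$ of degree at most $n/2$. Time reversal and (\ref{w}) make (\ref{amp}) odd in $\varepsilon$. The orders $n\ge4$ therefore contribute only $O(\varepsilon\theta^4)+O(\theta^{N+1})$.

For the lower orders, use
$$\log\hat G=\ii\varepsilon\,\bA\cdot\bM_{\Lambda'}+\tfrac\ii2\varepsilon^2\bA\cdot\bQ_{\Lambda'}+O(\varepsilon^3).$$
We have omitted one term $\bk$ at the right end of $\Lambda'$, which does not contribute to (\ref{amp}) through third order. Single commutators with $A$ have zero trace over $\bA$, while
$$\tr_{\bA}[\bA\cdot{\bf X},[\bA\cdot{\bf Y},A^a]]=\tfrac\ii3s(s+1)\,\epsilon^{abc}[X^b,Y^c].$$
Through third order, $\tr_{\bA}\hat G^\dagger A\hat G$ is thus $\frac13s(s+1)\varepsilon^3Q_{\Lambda'}$ plus a polynomial in $\bM_{\Lambda'}$. That polynomial commutes with $h_{y-1}$, so it is orthogonal to $j_{y-1}=\ii[h_{y-1},S_y]$. With (\ref{spec}) we obtain
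$$\phi(\Pi A)=(1+o(1))\,s^2\varepsilon^3Q^j/3 .$$
The same holds for $\phi(\Pi\bar m)$, because $\Pi$ has rank one and $\bar m-A=O(\theta)$.

Finally, $\ave{j_{y-1}m_{y+r}}$ vanishes for $r<-R-1$ and is $O(\theta)$ for $|r|\le r_0$. For $r>r_0$ we sum the geometric series given by (\ref{spec}) and (\ref{gamma}). Since $L\varepsilon^2\to\infty$ and $s^2\varepsilon\to\infty$, the result is the second estimate in (\ref{static}). \hfill$\square$

\medskip
{\em Discussion.--} The finite bound of Ref.~\cite{prosen} arises because the almost conserved operator is used only until a signal can reach its ends. For a bilocal operator, Eq.~(\ref{intq}) ties the lifetime to the transport of the charge itself, and this feedback is incompatible with normal diffusion. In particular, the Green-Kubo integrals assumed finite in Ref.~\cite{prosen} diverge in both of its examples.

Several gaps remain. The exponents $1/7$ and $1/4$ in Theorem 1 are not expected to be optimal, and we have not excluded isolated temperatures at which $Q^j$ vanishes. Theorem 2 has the expected exponent, but it bounds a running maximum and is restricted to infinite temperature. It is also one-sided: for the Hubbard chain our only upper bound is (\ref{upper}), so the inequality $z\ge3/2$ is still open. The gates (\ref{flat}) may allow the averaging method of Ref.~\cite{takasan} to be applied to that problem.

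\end{document}
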